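# Bergman kernels on towers of coverings: the Kazhdan–Yau problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** A statement attributed to Kazhdan by Yau says that the Bergman metrics of a tower of coverings of a complex manifold converge to the Bergman metric of the top. We prove this for every smooth algebraic variety, and we show that it is false for general complex manifolds. The positive result follows from a bound on the small eigenvalues of the Hodge Laplacian that is uniform over all finite covers, however they ramify at infinity. The bound also gives convergence of all normalized Hodge numbers. As an application, canonical forms separate points on all high covers of arithmetic locally symmetric varieties and of moduli spaces of curves. This was left open by Yeung.

## 1. Introduction

Let a group $\Gamma$ act freely, properly discontinuously and holomorphically on a connected complex $n$-manifold $\tilde M$, with quotient $M$. A *tower* is a sequence $M_i=\Gamma_i\backslash\tilde M$, where the $\Gamma_i$ are decreasing normal subgroups of finite index with trivial intersection. The *top* $\tilde M$ need not be simply connected.

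Write $A(N)$ for the Hilbert space of $L^2$ holomorphic forms of top degree on $N$, and $B_N$ for its reproducing kernel. The tower is *Bergman stable* if the pullbacks of the $B_{M_i}$ converge locally uniformly to $B_{\tilde M}$. The Bergman forms $\sqrt{-1}\,\partial\bar\partial\log B_{M_i}(x,x)$ then converge wherever $B_{\tilde M}(x,x)>0$.

### Previous results

The problem comes from Kazhdan's work on conjugates of arithmetic varieties [Ka]. Yau [Ya, p. 139] stated the convergence of Bergman metrics for arbitrary complex manifolds; see [CF] for the history. After work of Rhodes [Rh], Donnelly [Do] and Baik–Shokrieh–Wu [BSW], stability was known in the following cases.

- $M$ is compact Kähler (Yoo–Yum [YY], using Lück's approximation theorem [Lü]; see also [CF, §4]).
- $M$ has a geometrically finite Kähler metric, and $\tilde M$ has nonzero $L^2$ holomorphic forms in degree $n$ and in no lower degree (Yeung [Y2]).
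- $M$ and $\tilde M$ satisfy conditions of Kähler hyperbolic type, or $M$ is a Riemann surface that has a Green function or a simply connected top (Chen–Fu [CF]).

Ohsawa's unstable example [Oh] is not a tower of unramified Galois coverings. To my knowledge, the problem was open both for quasi-projective varieties and for general complex manifolds.

### New results

**Theorem A.** *Let $M$ be a smooth complex algebraic variety or, more generally, a Zariski open subset of a compact complex manifold bimeromorphic to a Kähler manifold. Then every tower over $M$ is Bergman stable, and*
$$\lim_{i\to\infty}\frac{\dim A(M_i)}{[\Gamma:\Gamma_i]}=\int_M B_{\tilde M}(x,x)<\infty .$$

Here $\dim A(M_i)$ is the geometric genus of a smooth compactification of $M_i$.

For the underlying result, let $M=X\setminus D$, with $X$ compact Kähler and $D$ a simple normal crossing divisor. Fix a Kähler metric of *Poincaré type* on $M$. This means that near $D$ it is quasi-isometric to products of Poincaré punctured discs and Euclidean discs. Such metrics exist, are complete, and have finite volume.

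For a covering $N\to M$, let $\mathcal H^{p,q}(N)$ be the space of $L^2$ harmonic $(p,q)$-forms, and let $(h_j)$ be an orthonormal basis. If $N$ is finite or Galois over $M$, let $\beta_N^{p,q}$ be the function on $M$ obtained from $\sum_j|h_j|^2$ by averaging over the fibres or by descent.

**Theorem B.**

1. *There are $C,\lambda_0>0$ such that, for every covering $N\to M$ of finite degree $m$, the Hodge Laplacian satisfies*
$$\operatorname{rank}\mathbf 1_{(0,\lambda]}(\Delta_N)\le \frac{Cm}{\log(1/\lambda)}\qquad(0<\lambda<\lambda_0).$$
2. *Let $\tilde M\to M$ be Galois with group $\Gamma$. Let $\Gamma_i$ be subgroups of finite index, not necessarily normal or nested. Suppose each $\gamma\ne1$ fixes a proportion of $\Gamma/\Gamma_i$ that tends to $0$. Then $\beta^{p,q}_{M_i}\to\beta^{p,q}_{\tilde M}$ in $L^1(M)$. In particular*
$$\frac{\dim\mathcal H^{p,q}(M_i)}{[\Gamma:\Gamma_i]}\longrightarrow \dim_\Gamma\mathcal H^{p,q}(\tilde M):=\int_M\beta^{p,q}_{\tilde M}<\infty .$$

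If $X$ is projective, the numerators are the Hodge numbers of the normalization of $X$ in $M_i$. It follows that the $L^2$ Hodge numbers of the top of a tower are invariant under $\operatorname{Aut}(\mathbb C)$ (§4).

Say that $A(N)$ *separates* if it has no base points and defines an injective immersion of $N$ into projective space.

**Theorem C.** *In each of the following cases, for every tower with the indicated top, $A(M_i)$ separates for all large $i$.*

1. *$M$ is compact Kähler and $A(\tilde M)$ separates.*
2. *$\tilde M$ is a bounded symmetric domain and $\Gamma$ is a neat arithmetic group.*
3. *$\tilde M$ is the Teichmüller space of a hyperbolic surface of finite type, and $\Gamma$ has finite index in a level subgroup, of level at least $3$, of the pure mapping class group.*

Case 1 answers the question posed in the introduction of [YY]. It was known under hyperbolicity assumptions [Y1, Wa]. In the noncompact cases Yeung proved immersion and left separation of points open [Y2, §4.4]. For results on multiples of the canonical bundle of ball quotients, see [Me].

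**Theorem D.** *There are connected open subsets $M$ and $M'$ of projective manifolds, of dimensions $3$ and $4$ and with fundamental group $\mathbb Z^2$, such that the following hold.*

1. *Every finite cover $N$ of $M$ has $A(N)=0$, but the universal cover has $A(\tilde M)\neq0$.*
2. *The universal cover $\tilde M'$ and all finite covers of $M'$ have positive definite Bergman metrics. For no tower with top $\tilde M'$ do these converge to the Bergman metric of $\tilde M'$.*

I do not decide stability for Stein manifolds or for compact non-Kähler manifolds.

### Method

We use Lück's integrality argument [Lü], an $L^2$ Poincaré lemma in the style of Zucker [Zu], and the Čech–de Rham complex. Jean [Je] uses a related comparison for infinite covers of curves, and the condition in Theorem B(2) is Farber's [Fa].

The difficulty is that the constants in the Poincaré lemma blow up as the ramification grows. We show that they are at most $C/\varepsilon$ after discarding $C\varepsilon m$ dimensions. Lück's logarithmic bound absorbs this polynomial loss.

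## 2. A uniform Poincaré lemma

In §§2–4, $\pi:N\to M=X\setminus D$ is a covering of finite degree $m$, and $0<\varepsilon<1/2$. The constants $C,c>0$ never depend on $N$ or $\varepsilon$. The operator $d$ has its maximal $L^2$ domain, and $\Delta=dd^*+d^*d$.

**Lemma 2.1.** *Consider the cusp $\{x+iy:y>y_0\}/\mathbb Z$, where $y_0>0$, with metric $(dx^2+dy^2)/y^2$. Take forms with values in the flat unitary line bundle of monodromy $e^{2\pi ia}$, $|a|\le1/2$. There is $c>0$, independent of $a$, such that $\Pi=\mathbf 1_{[0,c\varepsilon^2)}(\Delta)$ has rank at most $2$ and vanishes in positive degrees unless $0<|a|<\varepsilon$. The same holds on a Euclidean disc, with $a=0$.*

*Proof.* The case of the disc is classical. On the cusp, the squared norms of $u$, of $g\,dx+f\,dy$ and of $h\,dx\wedge dy$ are
$$\int|u|^2y^{-2},\qquad\int|f|^2+|g|^2,\qquad\int|h|^2y^2,$$
with respect to $dx\,dy$.

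*Degree 2.* Put $g=\int_y^\infty h$. Then $d(g\,dx)=h\,dx\wedge dy$, and Hardy's inequality gives $\int|g|^2\le4\int|h|^2y^2$. Hence $\Delta_2\ge1/4$.

*Degree 0.* Let $Q=(0,1)\times(y_0,y_0+1)$. For $v$ vanishing near $y=y_0$ we have Hardy's inequality $\int|v|^2y^{-2}\le4\int|v_y|^2$. Using a cutoff, we get $\|u\|\le C(\|du\|+\|u\|_Q)$. The Poincaré inequality on $Q$ then gives $\|u\|\le C\|du\|$ whenever $\int_Qu=0$.

So $\mathbf 1_{[0,c)}(\Delta_0)$ has rank at most one. If $a=0$, its range consists of the constants. If $a\neq0$, Fourier expansion in $x$ gives $\Delta_0\ge ca^2$.

*Degree 1.* Let $g\,dx+f\,dy$ be closed and $L^2$. Its Fourier coefficients, indexed by $\xi\in a+\mathbb Z$, satisfy $g_\xi'=2\pi i\xi f_\xi$. For $\xi\ne0$ put $u_\xi=g_\xi/(2\pi i\xi)$. If $\xi=0$ occurs, then $g_0$ is constant and square integrable, hence zero, and we put $u_0=\int_{y_0}^yf_0$. With Hardy's inequality for $u_0$, this defines an $L^2$ primitive.

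Thus $\Delta_1$ has no kernel. It is therefore unitarily equivalent to the direct sum of $\Delta_2$ and the restriction of $\Delta_0$ to $(\ker\Delta_0)^\perp$. The lemma follows. ∎

A *box* is a polydisc $U\subset X$, centred at the origin of a chart and relatively compact in it, where the chart is such that $D$ is a possibly empty union of coordinate hyperplanes.

**Lemma 2.2.** *Let $U$ be a box. There are operators $H$ and $\Pi$ on the $L^2$ forms on $\pi^{-1}(U\cap M)$, of degrees $-1$ and $0$, such that*
$$\alpha=dH\alpha+\Pi\alpha\quad\text{for every closed }\alpha .$$
*Moreover $\|H\|\le C_U/\varepsilon$, and $\Pi$ has rank at most $C_U\varepsilon m$ in positive degrees.*

*Proof.* We may use the product metric. On $U\cap M$, the local system $\pi_*\mathbb C$ is an orthogonal sum of $m$ flat unitary line bundles. Each has parameters $a_j\in[-1/2,1/2]$, one for each punctured factor.

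Fix one line bundle. On the $j$th factor let $\Pi_j$ be as in Lemma 2.1, and put $H_j=d^*\Delta^{-1}(1-\Pi_j)$. Then $\|H_j\|\le C/\varepsilon$. Extend these operators to the product with the usual sign rule.

The adjoint $H_j^*$ preserves the domain of $d^*$ on its factor, and that domain is the graph closure of the test forms. So if $\theta$ is a product of test forms, then $H_j^*\theta$ lies in the domain of $d^*$ on the product, and
$$(d^*H_j^*+H_j^*d^*)\theta=(1-\Pi_j)\theta .$$
Such products span a dense space of test forms. Pairing with a closed $\alpha$ gives $dH_j\alpha=\alpha-\Pi_j\alpha$. In particular $\Pi_j\alpha$ is closed. Iteration gives the required identity, with
$$H=H_1+H_2\Pi_1+\dots+H_n\Pi_{n-1}\cdots\Pi_1,\qquad \Pi=\Pi_n\cdots\Pi_1 .$$
This $\Pi$ has rank at most $2^n$. It vanishes in positive degrees unless $0<|a_j|<\varepsilon$ for some $j$.

Each local monodromy is a permutation of $m$ points. A cycle of length $e$ contributes the $e$th roots of unity, and at most $2\varepsilon e$ of these have $0<|a|<\varepsilon$. So at most $2n\varepsilon m$ of the line bundles are exceptional. ∎

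## 3. Small eigenvalues

For $U\subset X$ open, let $L^q(U)$ be the space of $q$-forms $\alpha$ on $\pi^{-1}(U\cap M)$ with $\alpha,d\alpha\in L^2$. Let $Z(U)\subset L^0(U)$ be the locally constant functions. Smooth functions on $X$ have bounded differential in the Poincaré metric, so they act on $L^\bullet$. By Lemma 2.2 with $C_U\varepsilon m<1$, the sheafification of $L^\bullet$ is a fine resolution of the sheaf $Z$.

We choose finite open covers of $X$, independent of $N$. Let $\mathfrak U_0=\{X\}$. For $t<2n$, let $\mathfrak U_{t+1}$ be a cover by small boxes, with a refinement map $r$ to $\mathfrak U_t$ such that $U_{r(b)}$ contains every box that meets $U_b$. Every nonempty intersection then satisfies
$$U_{b_0\dots b_p}\subset U_{b_0}\subset U_{r(b_0)\dots r(b_p)}.\tag{3.1}$$

Let $\mathfrak V$ be the cover by open stars of a triangulation compatible with the strata of $D$, fine enough to refine $\mathfrak U_{2n}$. The sheaf $Z$ is constant on open simplices, so $\mathfrak V$ is a Leray cover for $Z$ [KS, Prop. 8.1.4].

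Give the Čech–de Rham complexes their $L^2$ norms and the differential $\mathbf D=\delta+(-1)^pd$. For a smooth partition of unity $(\rho_a)$ subordinate to $\mathfrak V$, put
$$\kappa(c)=\sum\rho_{a_0}\,d\rho_{a_1}\wedge\dots\wedge d\rho_{a_p}\wedge c_{a_0\dots a_p}$$
(compare [BT, §9]). Then $\|\kappa\|\le C$. Since $\sum\rho_a=1$, we have $d\kappa=\kappa\mathbf D$, and $\kappa$ is the identity on global forms. Hence $\kappa$ induces an isomorphism
$$\check H^k(\mathfrak V,Z)\cong H^k(L^\bullet(X)).\tag{3.2}$$
In particular the $L^2$ cohomology of $N$ is finite dimensional and is represented by harmonic forms.

**Proposition 3.1.** *The closed $L^2$ $k$-forms on $N$ have a subspace of codimension at most $C\varepsilon m$ on which*
$$\alpha=\kappa(c)+d\eta,\qquad \|c\|+\|\eta\|\le C\varepsilon^{-k}\|\alpha\| .$$
*Here $c\in C^k(\mathfrak V,Z)$ is a cocycle, and $c,\eta$ depend linearly on $\alpha$.*

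*Proof.* Start with $c_0=\alpha\in C^0(\mathfrak U_0,L^k)$. Suppose that $p<k$ and that $c_p\in C^p(\mathfrak U_p,L^{k-p})$ is killed by $d$ and $\delta$.

By (3.1), each component of $r^*c_p$ is the restriction of a closed form of positive degree on a box. Require that $\Pi$ kill all these forms. This imposes at most $C\varepsilon m$ linear conditions on $\alpha$. Lemma 2.2 then gives $e_p\in C^p(\mathfrak U_{p+1},L^{k-p-1})$ with
$$(-1)^pde_p=r^*c_p,\qquad\|e_p\|\le C\varepsilon^{-1}\|c_p\| .$$
Put $c_{p+1}=r^*c_p-\mathbf De_p=-\delta e_p$. It is again killed by $d$ and $\delta$.

After $k$ steps, $c_k$ takes values in $Z$. Refine everything to $\mathfrak V$, and take $c=c_k$ and $\eta=\sum_p\kappa(e_p)$. ∎

**Lemma 3.2** (Lück's argument). *An integer matrix $T$ has at most $\|T\|_{HS}^2/(2\log(1/\varepsilon))$ singular values in $(0,\varepsilon)$.*

*Proof.* The product of the nonzero eigenvalues $\sigma^2$ of $T^*T$ is a positive integer. If $s$ of the $\sigma$ lie in $(0,\varepsilon)$, then $0\le\sum\log\sigma^2\le-2s\log(1/\varepsilon)+\sum\sigma^2$. ∎

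*Proof of Theorem B(1).* For each nonempty intersection $V$ of members of $\mathfrak V$, choose a point of the connected set $V\cap M$. Evaluation on the fibre over this point identifies $Z(V)$ with a subspace of $\mathbb C^m$. The identification is isometric up to the factor $\operatorname{vol}(V\cap M)^{1/2}$.

This subspace is defined by at most $m$ equations of the form $b(y)=b(y')$. The restriction maps are induced by permutation matrices. Hence $C^{k-1}(\mathfrak V,Z)=\ker J$ and $\delta=\delta'|_{\ker J}$ for integer matrices $J,\delta'$, and the stacked matrix $T=\binom{\delta'}{J}$ satisfies $\|T\|_{HS}^2\le Cm$.

Let $\alpha$ be exact and belong to the subspace of Proposition 3.1. By (3.2), $c$ is a coboundary, so $(c,0)\in\operatorname{im}T$. By Lemma 3.2, after imposing at most $Cm/\log(1/\varepsilon)$ further linear conditions we can solve $Tb=(c,0)$ with $\|b\|\le C\varepsilon^{-1}\|c\|$. Then $\alpha=d(\kappa(b)+\eta)$.

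Thus, on a subspace of codimension at most $Cm/\log(1/\varepsilon)$ in the exact forms,
$$\alpha=d\beta,\qquad\|\beta\|\le C\varepsilon^{-2n-1}\|\alpha\|.\tag{3.3}$$

Let $E$ be the spectral subspace of $\Delta_N$ for $[\mu,\lambda]$, where $\mu>0$. Take $\varepsilon=\lambda^{1/(4n+4)}$. If $\alpha\in E$ satisfies (3.3), then
$$\|\alpha\|^2=\langle d^*\alpha,\beta\rangle\le C\lambda^{1/2}\varepsilon^{-2n-1}\|\alpha\|^2=C\varepsilon\|\alpha\|^2 .$$
For small $\lambda$ this forces $\alpha=0$. Hence $\dim(E\cap\operatorname{im}d)\le Cm/\log(1/\lambda)$.

Finally, $E=(E\cap\operatorname{im}d)\oplus(E\cap\operatorname{im}d^*)$, and $d$ injects the second summand into the first. Let $\mu\to0$. ∎

## 4. Convergence

Let $P$ be the harmonic projection on $N$. For $K\subset M$, let $1_K$ be multiplication by the indicator function of $\pi^{-1}K$.

Fix an even Schwartz function $\varphi$ with $0\le\varphi\le1$, $\varphi(0)=1$ and $\operatorname{supp}\hat\varphi\subset[-1,1]$. Put $T_R=\varphi(R\sqrt\Delta)$. By finite propagation speed [CGT], the kernel $T_R(x,y)$ vanishes when $\operatorname{dist}(x,y)>R$, and $T_R(x,x)$ depends only on the ball of radius $R+1$ about $x$.

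For large $R$,
$$0\le T_R-P\le \mathbf 1_{(0,1/R]}(\Delta)+CR^{-1}(1+\Delta)^{-2n},\qquad T_R\le C(1+\Delta)^{-2n}.$$
Over a compact $K\subset M$, local elliptic regularity bounds the diagonal of the kernel of $(1+\Delta)^{-2n}$, uniformly over all coverings. Theorem B(1) therefore gives
$$\operatorname{tr}\big(1_K(T_R-P)1_K\big)\le C_K\,m/\log R .\tag{4.1}$$

**Lemma 4.1.** *For each $\varepsilon$ there is a compact $K'\subset M$ such that $\operatorname{tr}(1_{M\setminus K'}P)\le C\varepsilon m$ for all $N$.*

*Proof.* Let $h$ be harmonic and belong to the subspace of Proposition 3.1. Then $\|h\|^2=\langle h,\kappa(c)\rangle$. The sum of $|\kappa(c)|^2$ over any fibre of $\pi$ is at most $C\|c\|^2$. Hence
$$\|h\|^2\le C\varepsilon^{-2n}\|h\|\Big(\|1_Kh\|+\operatorname{vol}(M\setminus K)^{1/2}\|h\|\Big).$$
For a large compact $K$, depending only on $\varepsilon$, this gives $\|h\|^2\le C_\varepsilon\|1_Kh\|^2$. By the min–max principle,
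$$P\le P_0+C_\varepsilon P1_KP,$$
where $P_0$ is a projection of rank at most $C\varepsilon m$.

Let $K'$ be the closed $R$-neighbourhood of $K$, and put $F=M\setminus K'$. Then $1_FT_R1_K=0$. Using $(T_R-P)^2\le T_R-P$ and (4.1), we get
$$\operatorname{tr}(1_FP)\le C\varepsilon m+C_\varepsilon\|1_F(P-T_R)1_K\|_{HS}^2\le C\varepsilon m+\frac{C_\varepsilon C_Km}{\log R}.$$
Take $R$ large. ∎

*Proof of Theorem B(2).* The metric is complete and Kähler, so all these operators preserve bidegree. Fix $(p,q)$. Let $t_{R,N}$ be the fibre average of the pointwise trace of $T_R$ on $(p,q)$-forms, and define $t_{R,\tilde M}$ by descent. Let $K\subset M$ be compact.

- By (4.1), $\|t_{R,M_i}-\beta^{p,q}_{M_i}\|_{L^1(K)}\le C_K/\log R$ for all $i$.
- Fix $R$ and $x\in K$. By the hypothesis on $\Gamma_i$, for a proportion tending to $1$ of the points of $M_i$ over $x$, the corresponding ball of radius $R+1$ in $\tilde M$ embeds in $M_i$. So $t_{R,M_i}\to t_{R,\tilde M}$ pointwise and boundedly on $K$.
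- By the spectral theorem, $t_{R,\tilde M}\to\beta^{p,q}_{\tilde M}$ pointwise and boundedly on $K$ as $R\to\infty$.

Hence $\beta^{p,q}_{M_i}\to\beta^{p,q}_{\tilde M}$ in $L^1(K)$. Lemma 4.1 and Fatou's lemma give integrability of the limit and convergence in $L^1(M)$. ∎

*Proof of Theorem A.* By the theorems of Nagata, Chow and Hironaka, some dense Zariski open subset of $M$ has the form $X\setminus D$. Removing a proper analytic subset changes neither the connectedness of a cover nor its space $A$. Over $X\setminus D$ we have $\mathcal H^{n,0}=A$. So Theorem B gives $B_{M_i}(x,x)\to B_{\tilde M}(x,x)$ in $L^1(M)$, and with it the formula for the limit.

By the mean value inequality, the pulled back kernels $B_{M_i}(x,y)$ are locally uniformly bounded. They are holomorphic in $(x,\bar y)$, so they form a normal family. Every subsequential limit agrees with $B_{\tilde M}$ on the diagonal, and hence everywhere. ∎

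**Hodge numbers and conjugation.** Let $X$ be projective, and let $\bar N$ be the normalization of $X$ in $N$. It has quotient singularities. Its cohomology has a Hodge decomposition by orbifold forms, with $h^{p,q}(\bar N)=\dim H^q(\bar N,\Omega^{[p]})$, where $\Omega^{[p]}$ is the sheaf of reflexive differentials [St, §1].

Orbifold forms are bounded in the Poincaré metric. Their inclusion in $L^\bullet$ is a map of fine resolutions of $Z$, so it is an isomorphism on cohomology. Since $P$ preserves bidegree, $\dim\mathcal H^{p,q}(N)=h^{p,q}(\bar N)$. These numbers are algebraic invariants, so Theorem B gives the following.

**Corollary 4.2.** *Let $X$ be projective and $\sigma\in\operatorname{Aut}(\mathbb C)$. The tops of a tower $(M_i)$ and of the conjugate tower $(M_i^\sigma)$ have the same $L^2$ Hodge numbers. In particular, one has a nonzero Bergman kernel if and only if the other does.*

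## 5. Separation of points

In this section $M$ is quasi-projective and $A(\tilde M)$ separates. This covers all cases of Theorem C. In case 1, the Bergman metric shows that $K_M$ is positive. In cases 2 and 3, $\tilde M$ is a bounded domain.

Put $G_i=\Gamma/\Gamma_i$, and regard forms on $M_i$ as forms on $\tilde M$. Pointwise norms refer to a $\Gamma$-invariant metric, and $\|\cdot\|_Q$ is the $L^2$ norm over $Q$.

### 5.1. Reduction to points in one fibre

**Lemma 5.1.** *For $f\in A(\tilde M)$ there are $f_i\in A(M_i)$ with $f_i\to f$ locally uniformly and $\|f_i\|_{M_i}\to\|f\|$. For any such sequence, any compact $Q\subset\tilde M$ and any $\eta>0$, there is a finite set $S\subset\Gamma$ such that, for large $i$,*
$$\sum_{g\in G_i\setminus\operatorname{im}S}\|g^*f_i\|_Q^2<\eta .$$

*Proof.* If $f$ is a finite combination of the forms $B_{\tilde M}(\cdot,y)$, take the same combination of the $B_{M_i}(\cdot,y)$ and apply Theorem A. Such $f$ are dense, and a diagonal argument gives the general case.

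Choose a compact $Q'$ carrying almost all the mass of $f$. For large $i$ it embeds in $M_i$ and carries almost all the mass of $f_i$. Take $S=\{\gamma:\gamma Q\cap Q'\neq\emptyset\}$. The estimate follows because the translates of $Q$ cover points of $M_i$ with multiplicity bounded independently of $i$. ∎

**Lemma 5.2.** *Fix $j$. For large $i$, $A(M_i)$ has no base points and defines an immersion. Moreover, two points with the same image under this immersion have the same image in $M_j$.*

*Proof.* We use Noetherianity, as in [Y2]. Forms in $A(M_i)$ extend to a smooth compactification, so they are algebraic. The locus in $M$ over which they fail to generate $1$-jets is Zariski closed and decreases with $i$. By Lemma 5.1 these loci have empty intersection, so they are eventually empty.

For large $i\ge j$, let $Y_i\subset M_j\times M_j$ be the image of the set of pairs identified by $A(M_i)$. The $Y_i$ are Zariski closed and decreasing. It suffices to show that their intersection is the diagonal.

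Suppose not. Then there are $x,y\in\tilde M$ with different images in $M_j$, and elements $\gamma_i\in\Gamma_j$, such that
$$|B_{M_i}(\gamma_iy,x)|^2=|B_{M_i}(x,x)|\,|B_{M_i}(y,y)| .$$
The right side has a positive limit. Apply Lemma 5.1 to $B_{M_i}(\cdot,x)$. It shows that, along a subsequence, $\gamma_i$ is congruent modulo $\Gamma_i$ to a fixed $\gamma\in\Gamma_j$. In the limit, $A(\tilde M)$ identifies the distinct points $x$ and $\gamma y$, a contradiction. ∎

It remains to exclude pairs of points in one fibre that escape to infinity as $i$ grows. We do this by a rank count.

### 5.2. A criterion

Let $\Lambda\cong\mathbb Z^r$ be a subgroup of $\Gamma$, and let $a$ be a unitary character of $\Lambda$. A form $F$ is *$a$-equivariant* if $l^*F=a(l)F$ for all $l\in\Lambda$. For $f\in A(\tilde M)$ put
$$f_a=\sum_{l\in\Lambda}\overline{a(l)}\,l^*f .$$
We use this only when the series converges absolutely and locally uniformly.

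Call $\Sigma\subset\tilde M$ *controlled* if there are

- a subgroup $\Lambda\cong\mathbb Z^r$, $r\ge0$, with $\bigcap_j\Gamma_j\Lambda=\Lambda$,
- an open set $\mathcal A$ of characters of $\Lambda$, of Haar measure greater than $3/4$,
- a compact $Q\subset\tilde M$, a constant $C$, and finitely many $f^\nu\in A(\tilde M)$ with convergent series,

such that, for all $a\in\mathcal A$ and $x\in\Sigma$,
$$\max_\nu|f_a^\nu(x)|>0,\qquad |F(x)|\le C\,\|F\|_Q\max_\nu|f^\nu_a(x)| .\tag{5.1}$$
Here $F$ ranges over the span of the $f_a^\nu$ and the $a$-equivariant elements of $\bigcup_iA(M_i)$.

**Proposition 5.3.** *If the images of finitely many controlled sets cover $M$, then $A(M_i)$ separates for large $i$.*

*Proof.* Suppose not. By Lemma 5.2, along a subsequence there are points $x_i$ in one controlled set $\Sigma$, elements $g_i\in G_i\setminus\{1\}$ and scalars $c_i$ such that
$$(g_i^*F)(x_i)=c_iF(x_i)\qquad\text{for all }F\in A(M_i).$$
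For each fixed $j$, we have $g_i\in\Gamma_j/\Gamma_i$ when $i$ is large. Since $\bigcap_j\Gamma_j\Lambda=\Lambda$, we can fix $j$ so that
$$C^2\sum_\nu\sum_{k\in\Gamma_j\Lambda\setminus\Lambda}\|k^*f^\nu\|_Q^2<1/8.\tag{5.2}$$

Put $H_i=\Gamma_j\Lambda/\Gamma_i$, and define
$$E:A(M_i)\to\mathbb C^{H_i},\qquad EF(h)=(h^*F)(x_i),$$
using a unit frame at $x_i$. Then $EF(hg_i)=c_iEF(h)$, so
$$\operatorname{rank}E\le|H_i|/2.\tag{5.3}$$
We will show that the rank is larger.

Let $\Lambda_i$ be the image of $\Lambda$ in $G_i$, and let $e_i$ be its order. For $F\in A(M_i)$ and a character $a$ of $\Lambda_i$, put $F_{[a]}=\sum_{l\in\Lambda_i}\overline{a(l)}\,l^*F$. Parseval's identity gives, for any compact $Q'$,
$$\sum_a\|F_{[a]}\|_{Q'}^2=e_i\sum_{l\in\Lambda_i}\|l^*F\|^2_{Q'}.\tag{5.4}$$

Consider the pairs $(h,a)$, where $h$ runs through representatives of $H_i/\Lambda_i$ and $a$ through the characters of $\Lambda_i$ that lie in $\mathcal A$. The characters of $\Lambda_i$ equidistribute, because $\bigcap_i(\Lambda\cap\Gamma_i)=1$. So for large $i$ there are more than $\frac34|H_i|$ pairs.

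Choose $\nu(a)$ maximizing $|f_a^\nu(x_i)|$, and choose approximants $f^\nu_i$ by Lemma 5.1. Define
$$\Phi_{h,a}=e_i^{-1}(h^{-1})^*\big(f_i^{\nu(a)}\big)_{[a]},\qquad
\mathsf M_{(h',a'),(h,a)}=\frac{(h'^*\Phi_{h,a})_{[a']}(x_i)}{f_{a'}^{\nu(a')}(x_i)} .$$
The square matrix $\mathsf M$ factors through $E$.

*Entries with $h'=h$.* These vanish unless $a'=a$. By (5.1), their contribution to $\|\mathsf M-I\|_{HS}^2/|H_i|$ is at most
$$C^2\sum_\nu e_i^{-1}\sum_a\big\|(f_i^\nu)_{[a]}-f_a^\nu\big\|_Q^2 .$$
This tends to $0$. Indeed, truncate both series to a large finite subset of $\Lambda$. The difference of the truncations tends to $0$ uniformly in $a$. The tail of $f_a^\nu$ is uniformly small. The tail of $(f_i^\nu)_{[a]}$ is small in mean square, by Parseval's identity and Lemma 5.1.

*Entries with $h'\ne h$.* Apply (5.1), and then (5.4) to the sum over $a'$. For fixed $(h,a)$, the sum of the squared moduli of these entries is at most
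$$C^2e_i^{-1}\sum_{k\in H_i\setminus\Lambda_i}\big\|k^*(f_i^{\nu(a)})_{[a]}\big\|_Q^2 .$$
Bound this by the sum over all $\nu$. Sum over $a$, using (5.4) again, and then over $h$. The total is at most
$$C^2|H_i|\sum_\nu\sum_{k\in H_i\setminus\Lambda_i}\|k^*f_i^\nu\|_Q^2 .$$
By Lemma 5.1 and (5.2), this is less than $|H_i|/8$ for large $i$.

Thus $\dim\ker\mathsf M\le\|\mathsf M-I\|_{HS}^2<|H_i|/4$ for large $i$. So $\operatorname{rank}\mathsf M>|H_i|/2$, which contradicts (5.3). ∎

A small neighbourhood of any point of $\tilde M$ is controlled: take $\Lambda=1$ and one form that does not vanish at the point. This proves **Theorem C(1)**.

### 5.3. Proof of Theorem C(2)

Fix a smooth toroidal compactification of $M$. It suffices to find, for each boundary point, a controlled set whose image contains the intersection of $M$ with a neighbourhood of that point.

We use the following facts from [AMRT, Ch. III]. Attached to the point is a rational parabolic subgroup, with unipotent radical $W$. The centre $U$ of $W$ contains the lattice $\Lambda=\Gamma\cap U$. There is a realization
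$$\tilde M=\{(w,\tau)\in U_{\mathbb C}\times\mathcal Z:\ \operatorname{Im}w-h_t(u,u)\in\mathcal C\},\qquad\tau=(u,t).$$
Here $\mathcal C$ is an open convex cone containing no line, $u$ ranges over a vector space, $t$ ranges over a bounded domain, and $h_t(u,u)\in\overline{\mathcal C}$ is real quadratic in $u$. The group $U$ acts by real translations of $w$.

The cones of the toroidal fan cover $\mathcal C$ and lie in $\overline{\mathcal C}$. A maximal cone gives a basis of $\Lambda=\mathbb Z^r$ and coordinates $z_j=e^{2\pi iw_j}$. The interior of the closure of $\Lambda\backslash\tilde M$ in $\mathbb C^r\times\mathcal Z$ maps locally biholomorphically to the compactification. Our boundary point is the image of a point $(z^0,\tau_0)$ of such a chart.

Let $\mathcal C^*\subset(0,\infty)^r$ be the open dual cone. We identify forms with their coefficients with respect to $dw\wedge d\tau$.

*Step 1: $\bigcap_j\Gamma_j\Lambda=\Lambda$.* An element $\gamma$ of this intersection commutes with the centralizer of $\Lambda$ in $\Gamma$, because it does so in every $G_j$. Work in the adjoint group, omitting the $\mathbb Q$-simple factors that are compact over $\mathbb R$. By Zariski density of arithmetic subgroups, $\gamma$ centralizes $W$ and every $\mathbb Q$-simple factor contained in the parabolic. In a simple adjoint group, the centralizer of the unipotent radical of a proper parabolic is the centre of that radical. So $\gamma\in U$.

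*Step 2: exponents.* A form in $A(M_i)$ has a Fourier expansion $\sum_\lambda c_\lambda(\tau)e^{2\pi i\lambda\cdot w}$. It is square integrable near the divisor of each ray $\mathbb R_+v$ of the fan, so $\lambda\cdot v>0$ whenever $c_\lambda\ne0$. Hence all its exponents lie in $\overline{\mathcal C^*}$.

*Step 3: Poincaré series with a single exponent.* Let $\lambda\in\mathcal C^*$. We claim that there is $f\in A(\tilde M)$ with the following properties. It decreases rapidly in $\operatorname{Re}w$, locally uniformly in the other variables. Its Fourier transform $\hat f(\cdot,\tau)$ in $w$ is supported in an arbitrarily small ball about $\lambda$. Finally, $\hat f(\lambda,\tau_0)\neq0$.

Write $\tau_0=(u_0,t_0)$. Choose $k\in A(\tilde M)$ that is not identically zero over $(0,t_0)$. By the mean value inequality, $k$ is bounded and square integrable along $U$-orbits, locally uniformly, and its restriction to the orbit varies continuously in $L^2$.

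Replace $k$ by $k(s^2w,su,t)$ for small $s>0$. Then $\hat k(\cdot,\tau_0)$ is not zero on the neighbourhood $\lambda-\mathcal C^*$ of $0$. So there is $\psi\in C_c^\infty(\mathcal C^*)$ with $(\psi*\hat k)(\lambda,\tau_0)\ne0$.

The function $\int\psi(\xi)e^{2\pi i\xi\cdot w}d\xi$ is bounded on $\tilde M$ and decreases rapidly in $\operatorname{Re}w$. Multiply $k$ by it. Then convolve along $U$ with a Schwartz function whose Fourier transform is a cutoff near $\lambda$. This proves the claim.

Write characters of $\Lambda$ as $l\mapsto e^{2\pi ia\cdot l}$, with $a\in\mathbb R^r$. Poisson summation gives
$$f_a=\sum_{\xi\in a+\mathbb Z^r}\hat f(\xi,\tau)\,z^\xi .$$
This sum has at most one nonzero term, and the exponent of that term lies in $\mathcal C^*$.

*Step 4: the monomial ideal of exponents.* Put
$$I(a)=\{m\in\mathbb Z^r:m+a\in\overline{\mathcal C^*}\}+\mathbb Z_{\ge0}^r .$$
This set is bounded below, so it has finitely many minimal elements by Dickson's lemma. In particular $I$ takes only countably many values. Also $I(a)\subset I(a')$ whenever $a'-a\in\overline{\mathcal C^*}$.

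Fix $v\in\mathcal C^*$. Consider the points $a_0$ such that $I(a_0-sv)=I(a_0+sv)$ for some $s>0$. By monotonicity they form an open set. On each line parallel to $v$, every value of $I$ is taken on an interval, so the complement of this set meets the line in a countable set. The set therefore has full measure.

Fix such an $a_0$, and let $m_\nu$ be the minimal elements of $I(a_0-sv)$. Then $m_\nu+a_0\in\mathcal C^*$, and $I(a)=I(a_0-sv)$ for all $a$ near $a_0$.

*Step 5: the estimate.* Choose radii $\rho_j'>\rho_j>|z^0_j|$ and a compact neighbourhood $B$ of $\tau_0$ with $\{|z_j|=\rho_j'\}\times B\subset\Lambda\backslash\tilde M$. Put
$$\Sigma=\{(w,\tau):|z_j|<\rho_j\text{ for all }j,\ \tau\in B\}\subset\tilde M .$$

Let $a$ be near $a_0$, and let $F=\sum_{m\in I(a)}c_m(\tau)z^{m+a}$ be any $a$-equivariant holomorphic form with exponents in $\overline{\mathcal C^*}$. For a suitable compact $Q$, Cauchy's estimates give $|c_m|\le C\|F\|_Q\,(\rho')^{-m}$ on $B$. Summing geometric series, we get
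$$|F|\le C\|F\|_Q\max_\nu|z^{m_\nu+a}|\quad\text{on }\Sigma .$$

Take $f^\nu$ from Step 3, with $\lambda=m_\nu+a_0$. After shrinking $B$, we have $|f^\nu_a|\ge c|z^{m_\nu+a}|$ on $\Sigma$ for $a$ near $a_0$. This proves (5.1) for $a$ in a neighbourhood of $a_0$.

Finitely many such neighbourhoods cover a set of characters of measure greater than $3/4$. By Steps 2 and 3, every form $F$ that must be tested has exponents in $\overline{\mathcal C^*}$. So $\Sigma$ is controlled, and Proposition 5.3 applies. ∎

### 5.4. Proof of Theorem C(3)

We use Kra's horocyclic coordinates on the Bers deformation spaces [Kr]; see also [EM]. Each pants decomposition gives global holomorphic coordinates $w$ on Teichmüller space, in which the group $\mathbb Z^n$ of twists about its curves acts by integer translations. With $z_j=e^{2\pi iw_j}$, we have
$$\mathbb Z^n\backslash\tilde M=\mathcal D\cap(\mathbb C^*)^n$$
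for a bounded domain $\mathcal D\subset\mathbb C^n$. The map to moduli space extends to a map from $\mathcal D$ to the Deligne–Mumford compactification, which is locally a quotient by a finite group. The images of these maps cover the compactification. After rescaling, we may assume that $\mathcal D$ lies in the unit polydisc.

By compactness, and because $\Gamma$ has finite index, it suffices to show that the preimage $\Sigma\subset\tilde M$ of a small polydisc about any point of any such $\mathcal D$ is controlled.

Put $\Lambda=\Gamma\cap\mathbb Z^n$. An element of $\bigcap_j\Gamma_j\Lambda$ centralizes $\Lambda$, so it fixes every curve of the decomposition. Elements of level at least $3$ are pure, and a pure mapping class that fixes a pants decomposition is a multitwist [Iv, Ch. 1]. So this intersection is $\Lambda$.

Fix a character $a_0$ of $\Lambda$ such that no extension of $a_0$ to $\mathbb Z^n$ is trivial on a basis vector. Almost every character has this property. For $a$ near $a_0$, the finitely many extensions of $a$ are given by vectors $b_\nu(a)\in(0,1)^n$ that depend continuously on $a$.

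Averaging over $\mathbb Z^n/\Lambda$ decomposes an $a$-equivariant $F\in A(M_i)$ as
$$F=\sum_\nu z^{b_\nu(a)}F_\nu(z)\,dw .\tag{5.5}$$
Each term is locally square integrable over $\mathcal D$, so each $F_\nu$ extends holomorphically to $\mathcal D$. Apply the maximum principle on a polydisc whose distinguished boundary avoids the coordinate hyperplanes. For a suitable compact $Q$, we obtain
$$|F|\le C\|F\|_Q\max_\nu|z^{b_\nu(a)}dw|\quad\text{on }\Sigma .$$

Take $\psi_\nu\in C_c^\infty((0,1)^n)$ with small support and equal to $1$ near $b_\nu(a_0)$. Put
$$f^\nu=\Big(\int\psi_\nu(\xi)e^{2\pi i\xi\cdot w}d\xi\Big)dw .$$
This form is square integrable on the product of upper half-planes, and hence on $\tilde M$. By Poisson summation, $f_a^\nu$ always has the shape (5.5), with constant $F_\nu$. For $a$ near $a_0$ it is a fixed nonzero multiple of $z^{b_\nu(a)}dw$. This proves (5.1) near $a_0$, and we conclude as in §5.3. ∎

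## 6. The counterexamples

Let $E$ be an elliptic curve. For $a\in E$, give $P_a=\mathcal O([a]-[0])$ its flat unitary metric. This identifies $E$ with the group of unitary characters of $\pi_1(E)$, and we give it Haar probability measure.

Fix a point $b\in E$ of infinite order, and a Hermitian metric on $L=\mathcal O([-b])$. Let $Y$ be the total space of $P_b^{-1}$, with its flat metric. We write points of $Y$ as $(z,w)$, with $z\in E$ and $w$ in the fibre.

The idea is to construct a weight on $Y$ that admits sections for many characters, but for no character of finite order.

**Proposition 6.1.** *There is a continuous $W:Y\to(0,\infty]$, with $W\ge e^{-|w|^2}$, that has the following properties. Let $\mathcal F_a$ be the space of holomorphic sections $f$ of the pullback of $L\otimes P_{a+b}$ to $Y$ with $\int_Y|f|^2W<\infty$.*

1. *$\mathcal F_a=0$ for every torsion point $a$.*
2. *On a set of $a$ of positive measure, there is a measurable family of nonzero $f(a)\in\mathcal F_a$ with bounded norms.*
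3. *For $s\ge2$, no nonzero holomorphic section of a line bundle on $Y$ is square integrable with weight $W^s$.*

*Proof.* Every holomorphic section has an expansion
$$f=\sum_{k\ge0}c_k\,\theta_{k,a}(z)\,w^k,$$
where $\theta_{k,a}$ is a section of unit $L^2$ norm of the degree one bundle $L\otimes P_{a+(k+1)b}$. The only zero of $\theta_{k,a}$ is $a+kb$. These sections are uniformly bounded, and we choose them measurably in $a$.

We will construct a smooth radial weight $W_0=\sum_{k\ge0}\omega_k(|w|)$, with $\omega_0=e^{-|w|^2}$ and $\omega_k\ge0$. Its moments $N_k=\int_{\mathbb C}|w|^{2k}W_0\ge1$ will be finite, and
$$\|f\|_0^2:=\int_Y|f|^2W_0=\sum_kN_k|c_k|^2 .$$

Let $a_1,a_2,\dots$ list the torsion points, each infinitely often, and put $z_k=a_k+kb$. Since $b$ has infinite order,
$$\theta_{k,a_k}(z_k)=0,\qquad\theta_{k-1,a}(z_k)\neq0\ \text{ for every torsion point }a.\tag{6.1}$$
We will also choose points $p_k=(z_k,w_k)$, with $R_k=|w_k|$ increasing to infinity, and force sections to vanish at them. Put $R_0=1$.

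**General position.** Let $V_k(a)$ be the $k$-dimensional space of sections of degree less than $k$ in $w$. We will arrange:

$(\mathrm I_k)$ For every torsion point $a$, no nonzero element of $V_k(a)$ vanishes at $p_1,\dots,p_k$.

For a given $a$, this says that a determinant is nonzero. In local holomorphic frames that determinant is holomorphic in $a$. So $(\mathrm I_k)$ implies the same assertion for all but finitely many $a\in E$.

Assume $(\mathrm I_{k-1})$, and let $a$ be a torsion point. The elements of $V_k(a)$ that vanish at $p_1,\dots,p_{k-1}$ form a line, and a generator has $c_{k-1}\ne0$. By (6.1), this generator restricts to a nonzero polynomial on the fibre over $z_k$. So $(\mathrm I_k)$ holds for all but countably many choices of $w_k$.

**An estimate at $a=a_k$.** Let $k\ge2$. Suppose that $\|f\|_0\le1$ and that $f$ vanishes at every $p_j$. Then $|c_l|\le N_l^{-1/2}\le1$. Put
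$$T_k=\sum_{l>k}N_l^{-1/2}R_k^l .$$
By (6.1), the term of degree $k$ is absent from the equation $f(p_k)=0$, while the term of degree $k-1$ is present. Dividing that equation by $R_k^{k-1}$ bounds $|c_{k-1}|$ by a multiple of $R_k^{-1}+T_k$. Now apply $(\mathrm I_{k-1})$ to the part of $f$ of degree at most $k-2$. We obtain
$$\max_{l\le k-2}|c_l|\le C_k\big(R_k^{-1}+T_k+T_{k-1}\big),\tag{6.2}$$
where $C_k$ depends only on $k$ and $p_1,\dots,p_{k-1}$. We take $C_1=1$ and make the $C_k$ increasing.

**The inductive step.** Suppose that $p_j$ and $\omega_j$ have been chosen for $j<k$. Choose a smooth radial bump $\omega_k$, supported in $|w|>k$, whose moments of order less than $k$ are at most $2^{-k}$, and whose $k$th moment is so large that
$$N_k^{-1/2}R_{k-1}^k\le2^{-k}/C_k.\tag{6.3}$$
A bump at a sufficiently large radius does this. Later bumps add at most $1$ to each of $N_0,\dots,N_k$, so upper bounds for these moments are now fixed.

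We also construct, for almost every $a$, sections $f_k(a)\in V_{k+1}(a)$ that vanish at $p_1,\dots,p_k$. Start with $f_0(a)=\theta_{0,a}$. By $(\mathrm I_{k-1})$, for almost every $a$ there is a unique
$$h_k(a)\in\theta_{k,a}w^k+V_{k-1}(a)$$
that vanishes at $p_1,\dots,p_{k-1}$. Put
$$f_k=f_{k-1}-\frac{f_{k-1}(p_k)}{h_k(p_k)}\,h_k .$$
If $a\neq a_k$, the denominator has degree $k$ in $w_k$ and the numerator has smaller degree. So, for almost every $a$, the correction tends to $0$ as $|w_k|\to\infty$.

We can therefore choose $w_k$ so that $(\mathrm I_k)$ holds, $R_k\ge R_{k-1}+2^kC_k$, and
$$\|f_k(a)-f_{k-1}(a)\|_0\le2^{-k-1}$$
outside a set of $a$ of measure at most $2^{-k-1}$. This completes the induction.

**Sections vanishing at all the $p_j$.** By (6.3) and the choice of $R_k$, the right side of (6.2) tends to $0$. Each torsion point equals $a_k$ for infinitely many $k$. So for torsion $a$, a section with $\|f\|_0<\infty$ that vanishes at all the $p_j$ is zero.

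On the other hand, for $a$ in a set of measure at least $1/2$, the $f_k(a)$ converge to a section $f(a)$ that vanishes at all the $p_j$. It satisfies $\|f(a)-f_0(a)\|_0\le1/2$, so it is nonzero and its norm is bounded independently of $a$.

**The weight.** Put
$$W=W_0+\chi_0(|w|)\,\big||w|-1\big|^{-2/3}+\sum_{j\ge1}\delta_j\chi_j\operatorname{dist}(\cdot,p_j)^{-4}.$$
Here $\chi_0$ is a compactly supported cutoff equal to $1$ near $|w|=1$. The $\chi_j$ are cutoffs equal to $1$ near $p_j$, with compact, locally finite supports.

Since $Y$ has real dimension $4$, finiteness of $\int|f|^2W$ forces $f(p_j)=0$ for all $j$. Conversely, if $f$ vanishes at all the $p_j$ and the $\delta_j>0$ are small enough, Cauchy's estimates give $\int|f|^2W\le C\|f\|_0^2$, uniformly in $a$. This proves (1) and (2).

For $s\ge2$, the weight $W^s$ is not integrable near any point of the real hypersurface $|w|=1$. A section that is square integrable for this weight vanishes on the hypersurface, and hence identically. This proves (3). ∎

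We use the following Fourier decomposition. Suppose a holomorphic map $M\to E$ induces an isomorphism on $\pi_1$. Let $A(M,P_a)$ be the space of $L^2$ holomorphic top forms with values in $P_a$. For a finite cover $N$, the space $A(N)$ is the sum of the $A(M,P_a)$ over a finite subgroup of $E$. For the universal cover,
$$A(\tilde M)=\int_E^\oplus A(M,P_a)\,da .$$

*Proof of Theorem D(1).* In the total space of $P_b^{-1}\oplus L^{-1}$, put
$$M=\{(y,v):y\in Y,\ |v|^2<W(y)\}.$$
This set is open and deformation retracts onto $E$. Its canonical bundle is the pullback of $P_b\otimes L$.

Expand an element of $A(M,P_a)$ in powers of $v$. The terms are orthogonal, and the coefficient of $v^s$ is square integrable with weight $W^{s+1}$. By Proposition 6.1(3), only $s=0$ survives. So $A(M,P_a)\cong\mathcal F_a$, and parts (1) and (2) of the proposition finish the proof. ∎

*Proof of Theorem D(2).* Choose Hermitian line bundles $L_1,L_2$ on $E$, of degrees $7$ and $-2$, with $L_1\otimes L_2^3=L$. Fix a nonzero smooth function $\chi\ge0$ supported in $[1,2]$. Put $R=e^{|w|^2}W\ge1$ and
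$$\Phi(y,r)=e^{-|w|^2}\Big(e^{-r}+R(y)^{-2}\chi\big(r/R(y)\big)\Big),$$
where the second term is $0$ if $R(y)=\infty$. This function is continuous and positive on $Y\times[0,\infty)$. In the total space of $P_b^{-1}\oplus L_1^{-1}\oplus L_2^{-1}$, put
$$M'=\{(y,u,v):|u|^2<\Phi(y,|v|^2)\}.$$
It deformation retracts onto $\{u=0\}$, and hence onto $E$.

In $A(M',P_a)$, the coefficient of $u^tv^s$ is a section over $Y$ of $L_1^{t+1}\otimes L_2^{s+1}\otimes P_{a+b}$. Its weight is a constant times $\int_0^\infty\Phi^{t+1}r^s\,dr$. We need four cases.

| $(t,s)$ | Degree on $E$ | Weight |
|---|---|---|
| $(0,0)$ | $5$ | at most $Ce^{-\lvert w\rvert^2}$ |
| $(0,1)$ | $3$ | at most $Ce^{-\lvert w\rvert^2}$ |
| $(1,0)$ | $12$ | at most $Ce^{-\lvert w\rvert^2}$ |
| $(0,2)$ | $1$ | comparable to $W$ |

By the first three rows, every form whose coefficient is affine linear in $(w,u,v)$ is square integrable. Line bundles of degree at least $3$ on $E$ are very ample. So these forms generate $1$-jets at every point of $M'$, for every $a$.

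Hence all finite covers and the universal cover have positive definite Bergman metrics. By compactness in $a$, their diagonal kernels also have a common positive lower bound on each compact set.

By the last row, the space of coefficients of $u^0v^2$ is $\mathcal F_a$. On $u=0$, write the diagonal Bergman kernel of a cover as $\sum_sB^{(s)}(y)|v|^{2s}$. By Proposition 6.1, $B^{(2)}$ vanishes identically for every finite cover, while $B^{(2)}_{\tilde M'}(y_0)>0$ at some point $y_0$.

Suppose the metrics of some tower converged to the Bergman metric of $\tilde M'$. By normal families, a subsequence of the diagonal kernels converges in $C^\infty_{\rm loc}$ to some $B'>0$. Then $\log(B_{\tilde M'}/B')$ is pluriharmonic. On the line $\{y=y_0,\ u=0\}$ it is harmonic and radial, hence constant. But the coefficient of $|v|^4$ is positive in $B_{\tilde M'}$ and zero in $B'$. This is a contradiction. ∎
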